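\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rc}[1]{\lVert#1\rVert_{rc}}

\begin{document}

\title[The free group detects nuclearity]{The reduced $C^*$-algebra of the free group detects nuclearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46L06; Secondary 46L10, 46L07, 22D25}
\keywords{Nuclear $C^*$-algebra, $C^*$-norm, free group, injective von Neumann algebra, correspondence, Khintchine inequality}

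\begin{abstract}
A $C^*$-algebra $B$ detects nuclearity if a $C^*$-algebra $A$ is nuclear as soon as $A\odot B$ has a unique $C^*$-norm. We prove that $C^*_r(\F_2)$ detects nuclearity. In fact, if $A$ is not nuclear and $\Gamma$ is any group containing $\F_2$, then $A\odot C^*_r(\Gamma)$ has at least $2^{\aleph_0}$ $C^*$-norms. We show that $A$ is nuclear if and only if the Khintchine inequality for free generators with coefficients in $A$ holds for the maximal tensor norm, and that otherwise the constants grow polynomially. As applications, we prove that every non-injective von Neumann algebra has a correspondence with $L(\F_2)$ which is not weakly contained in the coarse one, and that injectivity is tested by the single inclusion $C^*_r(\F_2)\subseteq\cB(\ell^2(\F_2))$.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Ever since Takesaki found in \cite{ta1} that the reduced $C^*$-algebra $C^*_r(\F_2)$ of the free group has tensor products with more than one $C^*$-norm, $C^*$-algebras have been sorted according to the partners with which this happens. One calls $(A,B)$ a \emph{nuclear pair} if the algebraic tensor product $A\odot B$ has a unique $C^*$-norm. Thus $A$ is nuclear when it forms a nuclear pair with every $B$. Kirchberg \cite{kir} showed that the partner $C^*(\F_\infty)$ tests the weak expectation property, that the partner $\cB(\ell^2)$ tests the local lifting property, and that these two algebras form a nuclear pair. So neither of them tests nuclearity, and an example of Pisier \cite{pi2} shows that they do not do so together.

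Borrowing a term from Kavruk \cite{kav}, we say that $B$ \emph{detects nuclearity} if $A$ is nuclear whenever $(A,B)$ is a nuclear pair. Kavruk found a four-dimensional operator system with the analogous property, and Harris \cite{har} recently found a three-dimensional one. This leaves the question of whether the original example $C^*_r(\F_2)$ detects nuclearity. We prove here that it does.

The closest earlier result that we know is due to Wiersma \cite{wie}. If the groups $\Lambda$ and $\Gamma$ both contain $\F_2$, then $C^*_r(\Lambda)\odot C^*_r(\Gamma)$ and $C^*(\Lambda)\odot C^*_r(\Gamma)$ have $2^{\aleph_0}$ $C^*$-norms. Ozawa and Pisier \cite{ozpi} obtained a continuum of norms on the tensor product of two non-nuclear von Neumann algebras. In these results the two factors have something in common, namely a free subgroup or a product of matrix algebras. A general non-nuclear $C^*$-algebra offers nothing of the kind. As far as we know, the question was open even for $A=C^*_r(\Lambda)$ with $\Lambda$ an arbitrary non-amenable group. Our main theorem puts no condition on $A$.

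\begin{theorem}\label{main}
Let $A$ be a $C^*$-algebra and let $\Gamma$ be a discrete group containing $\F_2$. Then either $A$ is nuclear, or $A\odot C^*_r(\Gamma)$ has at least $2^{\aleph_0}$ distinct $C^*$-norms.
\end{theorem}

The failure of uniqueness is already visible on the linear span of free generators, where the ratio of the maximal to the minimal norm grows like a power of the number of generators (Theorem \ref{khin}). For von Neumann algebras we obtain that $M$ is injective if and only if all its correspondences with $L(\F_2)$ are weakly contained in the coarse one (Theorem \ref{vn}). This may be compared with the theorem of Gaboriau and Lyons \cite{galy}, which finds in every non-amenable group a measurable substitute for a free subgroup. Here the substitute is a correspondence.

The method is as follows. Any $d$ unitaries in a tracial von Neumann algebra define a homomorphism $u$ on the free group $\F_d$. It may have a large kernel, and so it need not extend to $C^*_r(\F_d)$. We damp it by Haagerup's positive definite function $r^{|g|}$. If the unitaries have a large spectral gap, there is a range of $r$ in which the damping is strong enough to make $r^{|g|}\tau(u(g))$ square summable, but weak enough to leave more correlation with $u$ than the minimal norm allows. The use of square summability thresholds for $r^{|g|}$ goes back to Haagerup \cite{ha1}, and it also underlies the exotic completions of Brown and Guentner \cite{brgu}. The spectral gap comes from the work of Connes \cite{con} and Haagerup \cite{ha2}, and the estimate for the minimal norm from Haagerup and Pisier \cite{hapi}. We do not decide whether $C^*_r(\Gamma)$ detects nuclearity for every non-amenable $\Gamma$, and we say nothing about embeddings of $L(\F_2)$ into a given factor.

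There are seven sections. Section \ref{s2} fixes notation and states the results that we quote. In Section \ref{s3} we construct the damped representations for semifinite von Neumann algebras, and in Section \ref{s4} we remove the trace. Section \ref{s5} proves the Khintchine characterization of nuclearity. Theorem \ref{main} is established in Section \ref{s6}, and Section \ref{s7} treats injectivity.

\section{Preliminaries}\label{s2}

All groups are discrete, and no separability is assumed. If $\pi$ and $\sigma$ are representations of $C^*$-algebras $A$ and $B$ with commuting ranges, we write $\pi\times\sigma$ for the representation $a\otimes b\mapsto\pi(a)\sigma(b)$ of $A\odot B$. It is contractive for the maximal norm.

For a group $\Gamma$ we denote the left regular representation by $\lambda$. The $C^*$-algebra and the von Neumann algebra that it generates are $C^*_r(\Gamma)$ and $L(\Gamma)$. A unitary representation of $\Gamma$ will be called \emph{normal} if it is equivalent to a subrepresentation of a multiple of $\lambda$. It then extends to a normal representation of $L(\Gamma)$, which we denote by the same letter. The free group $\F_d$ has free generators $g_1,\dots,g_d$ and word length $|\cdot|$. Recall that $\F_2$ contains a copy of $\F_d$ for every $d$.

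For a $C^*$-algebra $D$ and $x=(x_1,\dots,x_d)\in D^d$ we put
\[
\rc{x}=\max\Big\{\Big\|\sum_i x_i^*x_i\Big\|^{1/2},\ \Big\|\sum_i x_ix_i^*\Big\|^{1/2}\Big\}.
\]
By Proposition 1.1 in \cite{hapi}, whenever $\F_d\subseteq\Gamma$ we have
\begin{equation}\label{hp}
\Big\|\sum_{i=1}^d x_i\otimes\lambda(g_i)\Big\|_{\min}\le 2\rc{x}.
\end{equation}

We will use the following standard facts about injectivity (see \cite{con,chef,efla} and the books \cite{broz,ta2}).
\begin{enumerate}
\item[(I1)] A $C^*$-algebra $A$ is nuclear if and only if $A^{**}$ is injective.
\item[(I2)] If $\pi$ is a normal representation of an injective von Neumann algebra, then $\pi\times\sigma$ is contractive for the minimal norm for every representation $\sigma$ which commutes with $\pi$.
\item[(I3)] If projections $q_\alpha$ in a von Neumann algebra $C$ increase to $1$ and each $q_\alpha Cq_\alpha$ is injective, then $C$ is injective.
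\item[(I4)] The crossed product $C=M\rtimes_\alpha\R$ of a von Neumann algebra $M$ by the modular group of a normal faithful semifinite weight is semifinite. It is called the \emph{core} of $M$. If $C$ is injective, then so is $M$, since $M$ is the fixed point algebra of the dual action of the amenable group $\R$.
\end{enumerate}

The next result is contained in Lemma 2.2 of \cite{ha2}, and rests on \cite{con}. The bar refers to the conjugate algebra.

\begin{theorem}\label{gap}
Let $N$ be a finite von Neumann algebra which is not injective. Then there are a non-zero central projection $z\in N$ and unitaries $u_1,\dots,u_n\in zN$ such that $\|\sum_{i=1}^n u_i\otimes\bar u_i\|_{\min}<n$.
\end{theorem}

We also need the analytic family of Pytlik and Szwarc (\S2 in \cite{pysz}), which realizes the positive definite functions of \cite{ha1} on one Hilbert space.

\begin{theorem}\label{ps}
There are representations $\omega_z$, $|z|<1$, of $\F_d$ by invertible operators on $\ell^2(\F_d)$ with the following properties.
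\begin{enumerate}
\item Each map $z\mapsto\omega_z(g)$ is analytic, and $\sup_g\|\omega_z(g)\|$ is locally bounded in $z$.
\item For $0\le r<1$ the representation $\omega_r$ is unitary, the vector $\delta_e$ is cyclic for it, and $\langle\omega_r(g)\delta_e,\delta_e\rangle=r^{|g|}$.
\item $\omega_0=\lambda$.
\end{enumerate}
\end{theorem}

By (1) and Cauchy's estimate there is a constant $c$ such that
\begin{equation}\label{lip}
\sup_{g\in\F_d}\|\omega_r(g)-\omega_s(g)\|\le c|r-s|,\qquad 0\le r,s\le\tfrac12.
\end{equation}

\begin{lemma}\label{normal}
Let $\sigma$ be a unitary representation of $\Gamma$ on $\cH$ and let $\xi\in\cH$. Suppose that $g\mapsto\langle\sigma(g)\xi,\xi\rangle$ is square summable, and that the vectors $T\sigma(g)\xi$, with $T\in\sigma(\Gamma)'$ and $g\in\Gamma$, span a dense subspace. Then $\sigma$ is normal.
\end{lemma}

\begin{proof}
By Godement's theorem (Theorem 13.8.6 in \cite{dix}), a square summable positive definite function has the form $\langle\lambda(g)\eta,\eta\rangle$. So $\sigma$ is normal on the cyclic subspace $\cH_\xi$ generated by $\xi$. Choose a maximal orthogonal family of non-zero invariant subspaces on which $\sigma$ is normal, and let $P$ be the projection onto the orthogonal complement of their sum. Let $T\in\sigma(\Gamma)'$. The polar decomposition of $PT|_{\cH_\xi}$ shows that $\sigma$ is normal on the closure of $PT\cH_\xi$. By maximality $PT\cH_\xi=0$. Hence $P=0$.
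\end{proof}

\section{Damped representations}\label{s3}

We begin by naming the object that we want to construct.

\begin{definition}\label{family}
A \emph{damped family of rank $d$} over a $C^*$-algebra $D$ consists of a non-degenerate representation $\pi$ of $D$ on a Hilbert space $\cH$, a number $r_0>0$, and unitary representations $\sigma_r$, $0\le r\le r_0$, of $\F_d$ on $\cH$ such that
\begin{enumerate}
\item each $\sigma_r$ commutes with $\pi$;
\item each $\sigma_r$ is normal;
\item $\sup_g\|\sigma_r(g)-\sigma_s(g)\|\le c|r-s|$ for some constant $c$;
\item the pair $(\pi,\sigma_0)$ is unitarily equivalent to $(\pi_0\otimes1,1\otimes\lambda)$ for some representation $\pi_0$ of $D$.
\end{enumerate}
The \emph{gain} of the family is the number
\[
\sup\Big\{\Big\|\sum_{i=1}^d\pi(x_i)\sigma_{r_0}(g_i)\Big\|:\ x\in D^d,\ \rc{x}\le1\Big\}.
\]
\end{definition}

By \eqref{hp}, a gain larger than $2$ shows that $\pi\times\sigma_{r_0}$ is not contractive for the minimal norm.

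\begin{proposition}\label{damp}
Let $C$ be a von Neumann algebra with a normal faithful semifinite trace $\Tr$, and let $q\in C$ be a non-zero projection of finite trace. Let $u_1,\dots,u_d$ be unitaries in $qCq$, and put
\[
\rho=\Big\|\sum_{i=1}^du_i\otimes\bar u_i\Big\|_{\min}.
\]
Then there is a damped family of rank $d$ over $C$, with $\pi$ normal, whose gain is at least $\frac12\sqrt{d/\rho}$.
\end{proposition}

\begin{proof}
We may assume that $\Tr(q)=1$, so that the restriction $\tau$ of $\Tr$ to $qCq$ is a tracial state. Let $u$ be the homomorphism from $\F_d$ to the unitary group of $qCq$ with $u(g_i)=u_i$, and let $T=\sum_iu_i\otimes\bar u_i$. We have
\[
\rho^2\ge(\tau\otimes\bar\tau)(T^*T)=\sum_{i,j}|\tau(u_i^*u_j)|^2\ge d\ge1.
\]
So $r_0=1/(2\sqrt\rho)$ is at most $\frac12$.

The algebra $C$ acts normally by left multiplication on $H=L^2(C,\Tr)q$. The formula $U(g)\zeta=\zeta u(g)^*$ defines a unitary representation of $\F_d$ on $H$ which commutes with this action. On $\cH=H\otimes\ell^2(\F_d)$ we set
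\[
\pi(x)=x\otimes1,\qquad\sigma_r(g)=U(g)\otimes\omega_r(g),\qquad 0\le r\le r_0.
\]
Condition (1) of Definition \ref{family} is clear, and (3) follows from \eqref{lip}. The unitary $W(\zeta\otimes\delta_h)=U(h)\zeta\otimes\delta_h$ commutes with $\pi$ and satisfies $W^*\sigma_0(g)W=1\otimes\lambda(g)$. This gives (4).

To prove (2), consider the unit vector $\xi=q\otimes\delta_e$. We have
\[
\langle\sigma_r(g)\xi,\xi\rangle=r^{|g|}\,\overline{\tau(u(g))}.
\]
Let $w$ run over all words of length $k$ in the letters $g_i^{\pm1}$, reduced or not. Then
\[
\sum_{|g|=k}|\tau(u(g))|^2\le\sum_w|\tau(u(w))|^2=(\tau\otimes\bar\tau)\big((T+T^*)^k\big)\le(2\rho)^k.
\]
Since $2\rho r^2\le\frac12$, it follows that
\[
\sum_{g\in\F_d}|\langle\sigma_r(g)\xi,\xi\rangle|^2\le\sum_{k=0}^\infty(2\rho r^2)^k\le2.
\]
Moreover, $\pi(x)\sigma_r(g)\xi=xu(g)^*\otimes\omega_r(g)\delta_e$. For fixed $g$ the element $xu(g)^*$ runs over $Cq$, which is dense in $H$. As $\delta_e$ is cyclic for $\omega_r$, these vectors span a dense subspace of $\cH$. So $\sigma_r$ is normal by Lemma \ref{normal}.

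Finally, $\pi(u_i)\sigma_{r_0}(g_i)\xi=q\otimes\omega_{r_0}(g_i)\delta_e$, and therefore
\[
\Big\langle\sum_{i=1}^d\pi(u_i)\sigma_{r_0}(g_i)\xi,\xi\Big\rangle=r_0d.
\]
Since $\rc{(u_1,\dots,u_d)}=\sqrt d$, the gain is at least $r_0\sqrt d=\frac12\sqrt{d/\rho}$.
\end{proof}

\begin{example}
Let $\Lambda$ be a group, let $s_1,\dots,s_d\in\Lambda$, and take $C=L(\Lambda)$, $q=1$ and $u_i=\lambda(s_i)$. By Fell's absorption principle, $\rho=\|\sum_i\lambda(s_i)\|$. The coefficient of $\sigma_r$ at $\xi$ is equal to $r^{|g|}$ if $g$ is a relation among the $s_i$, and to $0$ otherwise. Thus the damping has only to overcome the growth of the set of relations. There may be many of these. For instance, $\Lambda$ may be a free Burnside group of large odd exponent, which is non-amenable \cite{ady} and has no element of infinite order.
\end{example}

Taking products of unitaries turns any spectral gap into a large one.

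\begin{proposition}\label{semifinite}
Let $C$ be a semifinite von Neumann algebra which is not injective. Then there are an integer $n\ge2$ and a number $0<\theta<1$ such that, for every $m\ge1$, there is a damped family of rank $n^m$ over $C$, with $\pi$ normal, whose gain is at least $\frac12\theta^{-m/2}$.
\end{proposition}

\begin{proof}
Fix a normal faithful semifinite trace. The projections of finite trace increase to $1$, so by (I3) the corner defined by one of them is not injective. Applying Theorem \ref{gap} to this corner, we obtain a non-zero projection $q$ of finite trace and unitaries $u_1,\dots,u_n\in qCq$ such that $T=\sum_iu_i\otimes\bar u_i$ has norm $\theta n$ with $\theta<1$. Since $\|T\|\ge1$, we have $\theta>0$ and $n\ge2$.

Now apply Proposition \ref{damp} to the $d=n^m$ unitaries $u_{i_1}\cdots u_{i_m}$, listed with repetitions. For these we have $\rho=\|T^m\|\le\theta^md$.
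\end{proof}

\section{Removing the trace}\label{s4}

In this section we carry damped families from the core of a von Neumann algebra to the algebra itself, and from there to a weakly dense $C^*$-subalgebra. The conditions of Definition \ref{family} survive these restrictions, so only the gain needs attention.

\begin{lemma}\label{dense}
Let $\pi$ be a non-degenerate representation of a $C^*$-algebra $D$, let $s_1,\dots,s_d\in\pi(D)'$, and let $K\ge0$. If $\|\sum_i\pi(x_i)s_i\|\le K\rc{x}$ for all $x\in D^d$, then $\|\sum_iy_is_i\|\le K\rc{y}$ for all $y\in(\pi(D)'')^d$.
\end{lemma}

\begin{proof}
Writing $x$ once as a first column and once as a first row embeds $(D^d,\rc{\cdot})$ isometrically into $M_d(D)\oplus M_d(D)$. Hence the bidual of this Banach space is $((D^{**})^d,\rc{\cdot})$. The normal extension of $\pi$ maps a direct summand of $D^{**}$ isomorphically onto $\pi(D)''$, so $y$ has a lift to $(D^{**})^d$ of the same norm. By Goldstine's theorem there is a net $x^\beta\in D^d$ with $\rc{x^\beta}\le\rc{y}$ such that $\pi(x_i^\beta)\to y_i$ in the weak operator topology for each $i$. Then $\sum_i\pi(x_i^\beta)s_i\to\sum_iy_is_i$ weakly, and the norm is weakly lower semicontinuous.
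\end{proof}

\begin{lemma}\label{core}
Let $M$ be a properly infinite von Neumann algebra with core $C$. Let $\pi$ be a normal unital representation of $C$ on $\cH$, let $s_1,\dots,s_d\in\pi(C)'$, and let $K\ge0$. If the inequality
\begin{equation}\label{bound}
\Big\|\sum_i\pi(x_i)s_i\Big\|\le K\rc{x}
\end{equation}
holds for all $x\in M^d$, then it holds for all $x\in C^d$.
\end{lemma}

\begin{proof}
We first pass to matrices. Let $I$ be a finite set, and choose isometries $v_t\in M$, $t\in I$, with orthogonal ranges. The map $X\mapsto\sum_{t,t'}v_tX_{tt'}v_{t'}^*$ is an injective $*$-homomorphism from $M_I(M)$ into $M$. In the representation $\pi$ it is implemented by the isometry $(\zeta_t)\mapsto\sum_t\pi(v_t)\zeta_t$ from $\cH^I$ to $\cH$, which intertwines $1\otimes s_i$ and $s_i$. Writing $\pi_I$ for the entrywise extension of $\pi$, we obtain
\begin{equation}\label{matrix}
\Big\|\sum_i\pi_I(X_i)(1\otimes s_i)\Big\|\le K\rc{X},\qquad X\in M_I(M)^d.
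\end{equation}

The algebra $C$ is generated by $M$ and by unitaries $w_t$, $t\in\R$, which implement the modular group $\alpha$. Let $D$ be the $C^*$-crossed product of $M$ by $\R$ with the \emph{discrete} topology, and let $\hat w_t$ be its canonical unitaries. Since this group is amenable, the full and the reduced crossed product coincide. So there is a $*$-homomorphism $j\colon D\to C$ with weakly dense range such that $j(a\hat w_t)=aw_t$. For each finite set $I\subseteq\R$, compressing the regular representation gives a unital completely positive map $\Psi_I\colon D\to M_I(M)$. On a finite sum $x=\sum_tx(t)\hat w_t$ it is given by
\[
\Psi_I(x)=\big[\alpha_{-t}(x(t-t'))\big]_{t,t'\in I}.
\]
By the Schwarz inequality, $\Psi_I$ does not increase the norm $\rc{\cdot}$ of a tuple.

Define an isometry $V\colon\cH\to\cH^I$ by $(V\zeta)_t=|I|^{-1/2}\pi(w_{-t})\zeta$. It intertwines $s_i$ and $1\otimes s_i$, and for a finite sum $x$ we have
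\[
V^*\pi_I(\Psi_I(x))V=\sum_t\frac{|I\cap(I+t)|}{|I|}\,\pi(x(t)w_t).
\]
As $I$ runs through a F\o lner net, the right side converges in norm to $\pi(j(x))$. So \eqref{matrix} gives $\|\sum_i\pi(j(x_i))s_i\|\le K\rc{x}$ for tuples of finite sums, and hence for all $x\in D^d$. Since $\pi(j(D))''=\pi(C)$, Lemma \ref{dense} completes the proof.
\end{proof}

\begin{theorem}\label{general}
Let $D$ be either a von Neumann algebra which is not injective or a $C^*$-algebra which is not nuclear. Then there are an integer $n\ge2$ and a number $0<\theta<1$ such that, for every $m\ge1$, there is a damped family of rank $n^m$ over $D$ whose gain is at least $\frac12\theta^{-m/2}$. In the first case $\pi$ can be taken to be normal.
\end{theorem}

\begin{proof}
Suppose first that $D$ is a non-injective von Neumann algebra. It is the direct sum of a finite and a properly infinite algebra, and one of the two summands, say $M$, is not injective. A family over $M$ gives a family over $D$ with the same gain, so it is enough to treat $M$. If $M$ is finite, we apply Proposition \ref{semifinite} to $M$. If $M$ is properly infinite, then its core is semifinite and not injective by (I4). We apply Proposition \ref{semifinite} to the core and restrict $\pi$ to $M$. By Lemma \ref{core}, with $s_i=\sigma_{r_0}(g_i)$, the restriction does not lower the gain.

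Now let $D$ be a non-nuclear $C^*$-algebra. By (I1) the first case applies to $D^{**}$. We restrict the normal representation $\pi$ to $D$. Since $\pi(D)''=\pi(D^{**})$, Lemma \ref{dense} shows that this does not lower the gain either.
\end{proof}

\section{The Khintchine inequality for the maximal norm}\label{s5}

To work in a fixed group, we induce the representations that we have constructed.

\begin{notation}
Suppose that $\F_d\subseteq\Gamma$. Choose representatives $t_y$ for the cosets $y\in\Gamma/\F_d$, with the identity representing the trivial coset. Define $b(\gamma,y)\in\F_d$ by $\gamma t_y=t_{\gamma y}b(\gamma,y)$. Given a damped family of rank $d$ on $\cH$, we define representations on $\ell^2(\Gamma/\F_d)\otimes\cH$ by
\[
\pi^\Gamma(x)=1\otimes\pi(x),\qquad
\sigma_r^\Gamma(\gamma)(\delta_y\otimes\zeta)=\delta_{\gamma y}\otimes\sigma_r(b(\gamma,y))\zeta.
\]
\end{notation}

\begin{lemma}\label{induce}
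The representations $\pi^\Gamma$ and $\sigma_r^\Gamma$ satisfy conditions (1)--(4) of Definition \ref{family}, with $\Gamma$ in place of $\F_d$. Moreover,
\[
\Big\|\sum_i\pi^\Gamma(x_i)\sigma_r^\Gamma(g_i)\Big\|\ge\Big\|\sum_i\pi(x_i)\sigma_r(g_i)\Big\|,\qquad x\in D^d.
\]
\end{lemma}

\begin{proof}
Conditions (1) and (3) are read off from the formulas. Induction preserves direct sums, subrepresentations and intertwiners, and it takes the regular representation of $\F_d$ to that of $\Gamma$. This gives (2) and (4). The copy of $\cH$ over the trivial coset is invariant under $\pi^\Gamma(D)$ and $\sigma_r^\Gamma(\F_d)$, and it carries the pair $(\pi,\sigma_r)$. This gives the inequality.
\end{proof}

\begin{definition}
For a $C^*$-algebra $A$ and $d\ge1$, let $K_d(A)$ be the least constant $K$ such that
\[
\Big\|\sum_{i=1}^da_i\otimes\lambda(g_i)\Big\|_{A\otimes_{\max}C^*_r(\F_d)}\le K\rc{a},\qquad a\in A^d.
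\]
\end{definition}

The Cauchy--Schwarz inequality gives $K_d(A)\le\sqrt d$ for every $A$. The next theorem shows that there is nothing between boundedness and polynomial growth.

\begin{theorem}\label{khin}
Let $A$ be a $C^*$-algebra. If $A$ is nuclear, then $K_d(A)\le2$ for all $d$. If $A$ is not nuclear, then there are $c,\beta>0$ such that
\[
K_d(A)\ge c\,d^{\beta},\qquad d\ge1.
\]
In particular, $A$ is nuclear if and only if $\sup_dK_d(A)<\infty$.
\end{theorem}

\begin{proof}
The first assertion is \eqref{hp}. Suppose that $A$ is not nuclear, and take $n$ and $\theta$ from Theorem \ref{general}. Define $\beta>0$ by $n^\beta=\theta^{-1/2}$. Given $d$, let $m\ge0$ be the integer with $n^m\le d<n^{m+1}$. We claim that $K_d(A)\ge\frac12\theta^{-m/2}$. For $m=0$ this holds because $K_d(A)\ge1$. For $m\ge1$, take the family of rank $n^m$ given by Theorem \ref{general} and induce it to $\Gamma=\F_d$. By Lemma \ref{induce}, $\sigma_{r_0}^\Gamma$ extends to a representation of $C^*_r(\F_d)$ which commutes with $\pi^\Gamma$, and $K_d(A)$ is at least the gain of the family. This proves the claim. Hence
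\[
K_d(A)\ge\tfrac12n^{m\beta}\ge\tfrac12n^{-\beta}d^{\beta}.\qedhere
\]
\end{proof}

\section{A continuum of norms}\label{s6}

We now let the parameter $r$ vary. The following statement contains Theorem \ref{main}.

\begin{theorem}\label{continuum}
Let $A$ be a $C^*$-algebra which is not nuclear, let $\Gamma$ be a group containing $\F_2$, and let $B$ be a $C^*$-algebra with $C^*_r(\Gamma)\subseteq B\subseteq L(\Gamma)$. For every $K>1$ there is an element $x\in A\odot B$ with $\|x\|_{\min}=1$ such that each number in $[1,K]$ is the value at $x$ of some $C^*$-norm on $A\odot B$.

In particular, $A\odot B$ has at least $2^{\aleph_0}$ $C^*$-norms. It has exactly that many if $A$ and $B$ are separable.
\end{theorem}

\begin{proof}
By Theorem \ref{general} there is a damped family over $A$, of some rank $d$, whose gain exceeds $2K$. Choose $a\in A^d$ with $\rc{a}\le1$ and $\|\sum_i\pi(a_i)\sigma_{r_0}(g_i)\|>2K$. Embed $\F_d$ in $\Gamma$ and put
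\[
x_0=\sum_{i=1}^da_i\otimes\lambda(g_i)\in A\odot B.
\]
Then $0<\|x_0\|_{\min}\le2$ by \eqref{hp}. Let $x=x_0/\|x_0\|_{\min}$.

Each $\sigma_r^\Gamma$ is normal, so it defines a representation of $B$ which commutes with $\pi^\Gamma$. Therefore
\[
\|y\|_r=\max\big\{\|y\|_{\min},\ \|(\pi^\Gamma\times\sigma_r^\Gamma)(y)\|\big\},\qquad y\in A\odot B,
\]
is a $C^*$-norm for every $r\in[0,r_0]$. We use the three remaining assertions of Lemma \ref{induce}. By condition (3), the function $r\mapsto\|x\|_r$ is continuous. By condition (4), $\|x\|_0=1$. By the inequality in that lemma, $\|x\|_{r_0}>K$. So the function takes every value in $[1,K]$.

If $A$ and $B$ are separable, then $A\odot B$ has a countable subset which is dense for the maximal norm. A $C^*$-norm is determined by its values on this subset, so there are at most $2^{\aleph_0}$ of them.
\end{proof}

Recall that a unitary representation is \emph{tempered} if it is weakly contained in the regular representation. The next corollary removes the assumption on the first group from the theorem of Wiersma quoted in Section \ref{s1}.

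\begin{corollary}
Let $\Gamma$ be a group containing $\F_2$ and let $\Lambda$ be any non-amenable group. Then $C^*_r(\Lambda)\odot C^*_r(\Gamma)$ and $C^*(\Lambda)\odot C^*_r(\Gamma)$ each have at least $2^{\aleph_0}$ $C^*$-norms. Moreover, $\Lambda\times\Gamma$ has a unitary representation which is not tempered, although its restrictions to $\Lambda$ and to $\Gamma$ are tempered.
\end{corollary}

\begin{proof}
By Lance's theorem \cite{lan}, $C^*_r(\Lambda)$ is not nuclear, and hence neither is $C^*(\Lambda)$. So Theorem \ref{continuum} applies to both. For the last assertion take a faithful unital representation of $C^*_r(\Lambda)\otimes_{\max}C^*_r(\Gamma)$. It does not factor through the minimal tensor product, which is $C^*_r(\Lambda\times\Gamma)$.
\end{proof}

Nuclearity can also be tested on a three-dimensional subspace of $C^*_r(\F_2)$.

\begin{corollary}
A unital $C^*$-algebra $A$ is nuclear if and only if the minimal and the maximal norm of $M_k(A)\odot C^*_r(\F_2)$ agree on all elements
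\[
a_0\otimes1+a_1\otimes\lambda(g_1)+a_2\otimes\lambda(g_2),\qquad a_0,a_1,a_2\in M_k(A),\ k\ge1.
\]
\end{corollary}

\begin{proof}
Theorem 1 in \cite{pi1} states the following. Let $E_j$, $j=1,2$, be a subspace of a unital $C^*$-algebra $A_j$ which contains $1$ and is spanned by unitaries generating $A_j$. If the inclusion of $E_1\otimes_{\min}E_2$ into $A_1\otimes_{\max}A_2$ is completely isometric, then $(A_1,A_2)$ is a nuclear pair. We apply this with $E_1=A_1=A$, $A_2=C^*_r(\F_2)$ and $E_2=\operatorname{span}\{1,\lambda(g_1),\lambda(g_2)\}$. It shows that the stated condition makes $(A,C^*_r(\F_2))$ a nuclear pair, and then $A$ is nuclear by Theorem \ref{main}. The converse is clear.
\end{proof}

\section{Injective von Neumann algebras}\label{s7}

A \emph{correspondence} between von Neumann algebras $M$ and $N$ is a pair of commuting normal representations $\pi$ of $M$ and $\sigma$ of $N^{\mathrm{op}}$. It is weakly contained in the coarse correspondence $L^2(M)\otimes L^2(N)$ exactly when $\pi\times\sigma$ is contractive for the minimal norm. We identify $L(\F_2)$ with its opposite algebra by means of $\lambda(g)\mapsto\lambda(g^{-1})$.

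\begin{theorem}\label{vn}
For a von Neumann algebra $M$ the following are equivalent:
\begin{enumerate}
\item $M$ is injective;
\item every correspondence between $M$ and $L(\F_2)$ is weakly contained in the coarse correspondence;
\item every unital completely positive map from $C^*_r(\F_2)$ to $M$ extends to a unital completely positive map from $\cB(\ell^2(\F_2))$ to $M$.
\end{enumerate}
\end{theorem}

\begin{proof}
That (1) implies (2) is (I2), and that (1) implies (3) is the definition of injectivity.

Suppose that $M$ is not injective. By Theorem \ref{general} there is a damped family over $M$ with $\pi$ normal and with gain larger than $2$. We induce it to $\Gamma=\F_2$. By Lemma \ref{induce} and \eqref{hp}, the pair $(\pi^\Gamma,\sigma^\Gamma_{r_0})$ is a correspondence whose product is not contractive for the minimal norm, even on $M\odot C^*_r(\F_2)$. Thus (2) implies (1).

It remains to deduce (1) from (3). Write $B=C^*_r(\F_2)$, and let $M$ act in standard form on a Hilbert space $H$. Assume that $M$ is not injective. Then neither is its commutant $M'$, which is anti-isomorphic to $M$. By the preceding paragraph there are a normal representation $\pi$ of $M'$ on a space $\cH$, a representation $\sigma$ of $B$ commuting with it, an element $x\in M'\odot B$ and a unit vector $\xi\in\cH$ such that
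\begin{equation}\label{violate}
\langle(\pi\times\sigma)(x^*x)\xi,\xi\rangle>\|x^*x\|_{\min}.
\end{equation}
Since $M'$ is in standard form, the normal state $y\mapsto\langle\pi(y)\xi,\xi\rangle$ is the vector state of a unit vector $\zeta\in H$. Let $V\colon H\to\cH$ be the partial isometry with $Vy\zeta=\pi(y)\xi$ which vanishes on $(M'\zeta)^\perp$. It intertwines the two actions of $M'$. So $p=V^*V$ belongs to $M$, and
\[
\varphi(b)=V^*\sigma(b)V+\langle b\delta_e,\delta_e\rangle(1-p),\qquad b\in B,
\]
defines a unital completely positive map from $B$ to $M$. As $p\zeta=\zeta$, we have
\begin{equation}\label{same}
\langle y\varphi(b)\zeta,\zeta\rangle=\langle\pi(y)\sigma(b)\xi,\xi\rangle,\qquad y\in M',\ b\in B.
\end{equation}

The algebra $B$ is exact, that is, the inclusion $B\subseteq\cB(\ell^2(\F_2))$ is a nuclear map (see \cite{broz}). By (3), $\varphi$ factors through this inclusion, and so $\varphi\colon B\to M$ is nuclear. Hence $y\otimes b\mapsto y\varphi(b)$ is contractive for the minimal norm on $M'\odot B$ (Theorem 3.8.5 in \cite{broz}). Together with \eqref{same}, this contradicts \eqref{violate}. Therefore $M$ is injective.
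\end{proof}

\begin{thebibliography}{99}

\bibitem{ady} S. I. Adyan, \emph{Random walks on free periodic groups}, Math. USSR-Izv. \textbf{21} (1983), 425--434.

\bibitem{brgu} N. P. Brown and E. P. Guentner, \emph{New $C^*$-completions of discrete groups and related spaces}, Bull. Lond. Math. Soc. \textbf{45} (2013), 1181--1193.

\bibitem{broz} N. P. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math., vol. 88, Amer. Math. Soc., Providence, RI, 2008.

\bibitem{chef} M.-D. Choi and E. G. Effros, \emph{Nuclear $C^*$-algebras and injectivity: the general case}, Indiana Univ. Math. J. \textbf{26} (1977), 443--446.

\bibitem{con} A. Connes, \emph{Classification of injective factors}, Ann. of Math. (2) \textbf{104} (1976), 73--115.

\bibitem{dix} J. Dixmier, \emph{$C^*$-algebras}, North-Holland, Amsterdam, 1977.

\bibitem{efla} E. G. Effros and E. C. Lance, \emph{Tensor products of operator algebras}, Adv. Math. \textbf{25} (1977), 1--34.

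\bibitem{galy} D. Gaboriau and R. Lyons, \emph{A measurable-group-theoretic solution to von Neumann's problem}, Invent. Math. \textbf{177} (2009), 533--540.

\bibitem{ha1} U. Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. \textbf{50} (1979), 279--293.

\bibitem{ha2} U. Haagerup, \emph{Injectivity and decomposition of completely bounded maps}, Operator algebras and their connections with topology and ergodic theory, Lecture Notes in Math., vol. 1132, Springer, Berlin, 1985, pp. 170--222.

\bibitem{hapi} U. Haagerup and G. Pisier, \emph{Bounded linear operators between $C^*$-algebras}, Duke Math. J. \textbf{71} (1993), 889--925.

\bibitem{har} S. J. Harris, \emph{Ubiquity of counterexamples to the Smith--Ward problem}, arXiv:2607.11001.

\bibitem{kav} A. S. Kavruk, \emph{On a non-commutative analogue of a classical result of Namioka and Phelps}, J. Funct. Anal. \textbf{269} (2015), 3282--3303.

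\bibitem{kir} E. Kirchberg, \emph{On non-semisplit extensions, tensor products and exactness of group $C^*$-algebras}, Invent. Math. \textbf{112} (1993), 449--489.

\bibitem{lan} E. C. Lance, \emph{On nuclear $C^*$-algebras}, J. Funct. Anal. \textbf{12} (1973), 157--176.

\bibitem{ozpi} N. Ozawa and G. Pisier, \emph{A continuum of $C^*$-norms on $\mathbb{B}(H)\otimes\mathbb{B}(H)$ and related tensor products}, Glasg. Math. J. \textbf{58} (2016), 433--443.

\bibitem{pi1} G. Pisier, \emph{A simple proof of a theorem of Kirchberg and related results on $C^*$-norms}, J. Operator Theory \textbf{35} (1996), 317--335.

\bibitem{pi2} G. Pisier, \emph{A non-nuclear $C^*$-algebra with the weak expectation property and the local lifting property}, Invent. Math. \textbf{222} (2020), 513--544.

\bibitem{pysz} T. Pytlik and R. Szwarc, \emph{An analytic family of uniformly bounded representations of free groups}, Acta Math. \textbf{157} (1986), 287--309.

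\bibitem{ta1} M. Takesaki, \emph{On the cross-norm of the direct product of $C^*$-algebras}, T\^ohoku Math. J. (2) \textbf{16} (1964), 111--122.

\bibitem{ta2} M. Takesaki, \emph{Theory of operator algebras II, III}, Springer, Berlin, 2003.

\bibitem{wie} M. Wiersma, \emph{$C^*$-norms for tensor products of discrete group $C^*$-algebras}, Bull. Lond. Math. Soc. \textbf{47} (2015), 219--226.

\end{thebibliography}

\end{document}
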